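# Every mean-zero step function is ergodic over almost every interval exchange

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix any irreducible permutation and any mean-zero step function $f$. We prove that, over almost every interval exchange with that permutation, the skew product defined by $f$ is ergodic, the fibre being the closed group generated by the values of $f$. For $f=\chi_{[0,1/2)}-\chi_{[1/2,1)}$ this removes the symmetry assumption from a theorem of Berk and Trujillo and answers a question of Chaika and Robertson. We also treat cocycles of bounded variation.

## 1. Results

Fix an irreducible permutation $\pi$ of $\{1,\dots,d\}$, $d\ge2$. Let $\Lambda$ be the open unit simplex in $\mathbb R^d$ with normalized Lebesgue measure. For $\lambda\in\Lambda$, cut $I=[0,1)$ into consecutive half-open intervals $I_\alpha$ of lengths $\lambda_\alpha$. The interval exchange $T=T_\lambda$ is
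$$Tx=x+(\Omega\lambda)_\alpha\quad(x\in I_\alpha),\qquad (\Omega v)_\alpha=\sum_{\pi(\beta)<\pi(\alpha)}v_\beta-\sum_{\beta<\alpha}v_\beta .$$
The rank of $\Omega$ is $2g$, where $g$ is the genus of $\pi$.

Throughout, $f:I\to\mathbb R$ has bounded variation and mean zero. We take such functions right-continuous, so $f(x)=f(0)+df((0,x])$ for a finite signed measure $df$ on $(0,1)$. Put
$$T_f(x,r)=(Tx,r+f(x)),\qquad S_nf=\sum_{0\le j<n}f\circ T^j .$$
Let $E(\lambda)$ be the closed group of all $a\in\mathbb R$ such that every bounded measurable $T_f$-invariant function on $I\times\mathbb R$ is a.e. invariant under $r\mapsto r+a$. This is Schmidt's group of essential values [Aa, §8.2]. For ergodic $T$, the map $T_f$ is ergodic on $I\times \mathbb R$ exactly when $E(\lambda)=\mathbb R$.

### Previous results

Let $f_0=\chi_{[0,1/2)}-\chi_{[1/2,1)}$. Over rotations, $f_0$ was treated by Conze and Keane [CK], and $\chi_{[0,\beta)}-\beta$ by Oren [Or]. For general interval exchanges, the best results I know are these.

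* Chaika and Robertson [CR] proved ergodicity for linearly recurrent $T$ and almost every step function. Their Question 1.4 asks whether $T_{f_0}$ is ergodic on $I\times\mathbb Z$ for almost every $T$.
* Berk and Trujillo [BT] answered this for the symmetric permutation $\pi(i)=d+1-i$ and left the other permutations open.
* Argentieri, Berk and Trujillo [ABT] proved ergodicity for almost every $T$ and almost every real step function with at least two jumps. This covers no prescribed function, and no integer-valued one.
* Cocycles with nonzero slope were treated by Conze and Frączek [CF] for $T$ of periodic type, and by Berk, Trujillo and Wu [BTW] for symmetric $T$.

### New results

**Theorem A.** Let $\pi$ be any irreducible permutation and $f$ any mean-zero step function. Let $G$ be the closed subgroup of $\mathbb R$ generated by the values of $f$. For almost every $\lambda$, the map $T_f$ is ergodic on $I\times G$ for the product of Lebesgue and Haar measures.

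In particular, Question 1.4 of [CR] has a positive answer, and "almost every step function" in [ABT] becomes "every step function". The exceptional set must depend on $f$, since $\psi\circ T-\psi$ is a step function whenever $\psi$ is.

**Theorem B.** Let $\pi$ be irreducible, and let $f$ have bounded variation and mean zero. For almost every $\lambda$:

* **(a)** Every jump $f(p)-f(p^-)$, $0<p<1$, belongs to $E(\lambda)$.
* **(b)** If $f$ is piecewise absolutely continuous (with finitely many pieces) and $\int f'\,dx\ne0$, then $T_f$ is ergodic on $I\times\mathbb R$.
* **(c)** If $f$ is absolutely continuous, then $T_f$ is ergodic on $I\times \mathbb R$ or $\sup|S_nf|\le n^{o(1)}$.

**Corollary C.** Let $g\ge2$ and $f(x)=\sum_{j\ge1}e^{-j}(a_j\cos2\pi jx+b_j\sin2\pi jx)$, with $a_j,b_j$ independent and uniform in $[-1,1]$. Almost surely, this analytic function gives an ergodic $T_f$ on $I\times\mathbb R$ for almost every $\lambda$.

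### Method

The proof in [BT] uses symmetry to bound Birkhoff sums at special times. In general these sums can grow polynomially. The obstructions to boundedness are the invariant distributions of Forni [Fo], which we use in Bufetov's form of finitely additive measures [Bu].

The new step is that a nonzero obstruction itself produces essential values. It gives a direction in $\Lambda$ such that moving $\lambda$ by about $1/N$ preserves most itineraries of length $N$, but changes $S_Nf$ by a bounded nonzero amount. When all obstructions vanish, a Denjoy–Koksma bound is available instead.

Combining a perturbation with Lusin's theorem in the parameter is an idea of [CR] and [ABT]. Those papers perturb the cocycle, whereas we keep it fixed and perturb the base. Using Zorich's deviation bound to find returns at good scales comes from [ABT].

## 2. Two general lemmas

Write $\mathcal T(\lambda,x)=(\lambda,T_\lambda x)$, and $S_nf(\lambda,x)$ for the Birkhoff sum over $T_\lambda$. By the Masur–Veech theorem, $T_\lambda$ is ergodic on a Borel set $\Lambda_0$ of full measure.

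**Lemma 1.** Let $Q\subset \mathbb R$ be a compact interval. The set $A_Q=\{\lambda\in\Lambda_0:E(\lambda)\cap Q=\emptyset\}$ is Borel. Let $\nu$ be a probability measure on a Borel set $A\subset A_Q$, and let $\varepsilon>0$. There is a compact $\mathcal K\subset A\times I$ with $(\nu\times\mathrm{Leb})(\mathcal K)>1-\varepsilon$ such that no sequences $z_i=(\lambda_i,x_i)$, $z_i'=(\lambda_i',x_i')$, $n_i\ge1$ satisfy all of the following:

1. $z_i,\ z_i',\ \mathcal T^{n_i}z_i,\ \mathcal T^{n_i}z_i'\in\mathcal K$;
2. $|z_i-z_i'|\to0$ and $|\mathcal T^{n_i}z_i-\mathcal T^{n_i}z_i'|\to0$;
3. $S_{n_i}f(z_i)$ stays at bounded distance from $E(\lambda_i)\cap E(\lambda_i')$;
4. $S_{n_i}f(z_i')-S_{n_i}f(z_i)\in Q$.

*Proof.* Let $\rho(x,r)=e^{-|r|}$. Choose Borel functions $\phi_1,\phi_2,\dots$ with $|\phi_l|\le\rho$ and with dense span in $L^1(I\times\mathbb R)$. Put
$$F_l(\lambda,x,r)=\limsup_{n\to\infty}\frac{\sum_{j<n}\phi_l(T_f^j(x,r))}{\sum_{j<n}\rho(T_f^j(x,r))}$$
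where the denominator diverges, and $F_l=0$ elsewhere. These functions are bounded, jointly Borel and $T_f$-invariant.

For $\lambda\in\Lambda_0$, the map $T_f$ is conservative by Atkinson's theorem [At]. By Hopf's ratio theorem [Aa, §2.2], $F_l(\lambda,\cdot)$ is the conditional expectation of $\phi_l/\rho$ on the invariant σ-algebra, for the measure $\rho\,dx\,dr$. So these functions span a dense subspace of the invariant functions in $L^1(\rho\,dx\,dr)$. Hence $E(\lambda)$ is their group of common periods in $r$.

Translations give a continuous action of $\mathbb R$ on the Polish space $\mathcal Y=L^1(e^{-|r|}dr)^{\mathbb N}$. The Borel map $\Phi(\lambda,x)=(F_l(\lambda,x,\cdot))_l\in\mathcal Y$ satisfies
$$\Phi(\mathcal T^nz)=S_nf(z)\cdot\Phi(z).$$
The set $\mathcal Y_Q$ of points fixed by some element of $Q$ is closed and invariant. So, for $\lambda\in\Lambda_0$, the function $\chi_{\mathcal Y_Q}(\Phi(\lambda,x))$ equals its $x$-average for a.e. $x$. Applying this to all rational intervals shows that the stabilizer of $\Phi(\lambda,x)$ is a.e. constant in $x$, and therefore equals $E(\lambda)$. It also shows that $A_Q$, and the set of $(\lambda,x)$ with stabilizer $E(\lambda)$, are Borel. By Lusin's theorem, choose $\mathcal K$ inside the latter set with $\Phi|_{\mathcal K}$ continuous.

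Suppose the sequences exist. Choose $e_i\in E(\lambda_i)\cap E(\lambda_i')$ with $S_{n_i}f(z_i)-e_i$ bounded. Along a subsequence, these numbers tend to some $a$, the differences in condition 4 tend to some $b\in Q$, and $z_i\to z$, $\mathcal T^{n_i}z_i\to\tilde z$ in $\mathcal K$. Since $e_i$ fixes $\Phi(z_i)$ and $\Phi(z_i')$, we get
$$a\cdot\Phi(z)=\Phi(\tilde z)=(a+b)\cdot\Phi(z).$$
Thus $b$ fixes $\Phi(z)$, contradicting $z\in\mathcal K$. ∎

The next lemma gives recurrence to sets that vary with the time scale.

**Lemma 2.** For each $\theta\in(0,1)$ there is $\varepsilon_0>0$ with the following property. Suppose $\sup|S_nf|=O(n^\theta)$, and measurable sets $Y_m\subset I$ satisfy
$$\liminf_{M\to\infty}\frac1M\sum_{0\le m<M}|I\setminus Y_m|<\varepsilon_0 .$$
Then for infinitely many $m$ there are $x$ and $n\in[2^m,2^{m+1})$ with $x,T^nx\in Y_m$ and $|S_nf(x)|\le1$.

*Proof.* Choose $s\in(0,1)$, and then $\varepsilon_0>0$, so that $1+2s<2^{1-\theta}s^{\varepsilon_0}$. Suppose the conclusion fails. After replacing finitely many $Y_m$ by $\emptyset$, no $m$ admits such $x,n$. Let $b_M(x)=\#\{m<M:x\notin Y_m\}$.

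Fix $x$. Let $P\subset\mathbb Z_{\ge0}$ lie in a block of $2^M$ consecutive integers, with $|S_if(x)-S_jf(x)|\le1$ for all $i,j\in P$. We claim that
$$\sum_{j\in P}s^{b_M(T^jx)}\le(1+2s)^M. \tag{1}$$
This is clear for $M=0$. To pass from $M$ to $M+1$, let $P_0=\{j\in P:T^jx\in Y_M\}$. Two elements of $P_0$ cannot differ by a number in $[2^M,2^{M+1})$, so $P_0$ lies in a block of $2^M$ integers. The rest of $P$ lies in two such blocks. On $P_0$ we have $b_{M+1}=b_M$, and on the rest $b_{M+1}=b_M+1$. This proves (1).

The set $\{0,\dots,2^M-1\}$ splits into $O(2^{\theta M})$ sets $P$ as above, uniformly in $x$. Sum (1), integrate in $x$, and apply Jensen's inequality:
$$2^Ms^{\int b_M}\le C\,2^{\theta M}(1+2s)^M .$$
Since $\int b_M\le\varepsilon_0M$ for infinitely many $M$, this contradicts the choice of $s$ and $\varepsilon_0$. ∎

## 3. Renormalization

### 3.1 Standard facts

We use Rauzy–Veech induction with Zorich's acceleration; see [Vi, Yo, Z1]. Norms of vectors and matrices are sums of absolute values of entries.

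**Towers.** For a.e. $\lambda$, step $k$ gives an initial interval $I^k\subset I$, with $I^0=I$. It is divided into $d$ intervals $I^k_\alpha$, with lengths $\lambda^k_\alpha$ and return times $q^k_\alpha$. The *floors* $T^jI^k_\alpha$, $0\le j<q^k_\alpha$, are intervals on which $T$ is a translation. They partition $I$, so $\sum_\alpha q^k_\alpha\lambda^k_\alpha=1$. A *passage* of level $k$ and type $\alpha$ is an orbit segment of length $q^k_\alpha$ starting in $I^k_\alpha$.

There are invertible nonnegative integer matrices $Z_k$ such that, with $B_{l,k}=Z_l\cdots Z_{k-1}$,
$$\lambda^l=B_{l,k}\lambda^k,\qquad q^k=B_{l,k}^{\mathsf T}q^l .$$
Each level-$l$ floor of type $\beta$ is a union of level-$k$ floors, exactly $B_{l,k}(\beta,\alpha)$ of which have type $\alpha$. For any $v\in\mathbb R^d$ put $v^k=B_{0,k}^{-1}v$.

**Cylinders.** Length vectors with the same first $k$ Zorich steps form a level-$k$ *cylinder*. These cylinders are disjoint and countable in number. On each of them the matrices $Z_0,\dots,Z_{k-1}$ and the left-to-right order of the labelled level-$k$ floors are constant. If $B_{0,k+1}(\lambda)^{-1}\lambda'$ is positive, then $\lambda'$ lies in the level-$k$ cylinder of $\lambda$. For a.e. $\lambda$, its cylinders in $\Lambda$ shrink to $\lambda$.

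**Ergodicity** (Zorich [Z1]). The normalized induction on the Rauzy class of $\pi$ has an ergodic invariant probability equivalent to Lebesgue measure. Let $(X,\mu,\sigma)$ be its invertible natural extension. We regard a typical $\lambda$ as the projection of a typical $\omega\in X$. Then $Z_k=Z(\sigma^k\omega)$, which also defines $Z_k$ for $k<0$, and $\log\|Z^{\pm1}\|$ is integrable. Some fixed positive matrix occurs, with positive probability, as a product of consecutive $Z_k$.

**Hyperbolicity** (Veech, Zorich, Forni; see [Z1, Fo, AV]). The Oseledets splitting of the cocycle $v\mapsto v^k$, grouped by the sign of the exponent, is
$$\mathbb R^d=V^s\oplus\ker\Omega\oplus V^u,\qquad\dim V^s=g .$$
The smallest exponent $-\theta_1<0$ is simple, with space $\mathbb R\lambda$. The space $V^s$ depends only on $\lambda$, measurably.

By the standard uniform estimates in Oseledets' theorem [BP], there are $\kappa>0$ and a measurable $K:X\to[1,\infty)$, with $K(\sigma^k\omega)=e^{o(k)}$, such that the projections of the splitting at $\omega$ have norm at most $K(\omega)$, and
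$$\|Z_l\|\,|v^{l+1}|\le K(\sigma^k\omega)e^{-\kappa|l-k|}|v^k|\qquad(v\in V^s,\ l\ge k,\ \text{ or }\ v\in V^u,\ l<k). \tag{2}$$
We also have, almost surely,
$$\|Z_k^{\pm1}\|=e^{o(k)},\qquad\lambda^k_\alpha=e^{-\theta_1k+o(k)},\qquad q^k_\alpha=e^{\theta_1k+o(k)}. \tag{3}$$
For the last two, the ergodic theorem gives $k^-<k<k^+$ with $k^+-k^-=o(k)$ and with $B_{k^-,k}$, $B_{k,k^+}$ positive. Then $|I^{k^+}|\le\lambda^k_\alpha\le|I^k|$ and $1/|I^{k^-}|\le q^k_\alpha\le1/\lambda^k_\alpha$.

### 3.2 Obstructions

For $v\in\mathbb R^d$, let $u_{v,k}$ be the continuous function on $[0,1]$ that vanishes at $0$ and is affine, with increment $v^k_\alpha$, on each level-$k$ floor of type $\alpha$. It is linear in $v$, and $u_{\lambda,k}(x)=x$.

Since $v^k=Z_kv^{k+1}$, the functions $u_{v,k}$ and $u_{v,k+1}$ agree at the endpoints of level-$k$ floors. On each such floor both have variation at most $\|Z_k\||v^{k+1}|$. Therefore
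$$u_{v,k}(1)=\sum_\alpha v_\alpha,\qquad\|u_{v,k+1}-u_{v,k}\|_\infty\le2\|Z_k\|\,|v^{k+1}|. \tag{4}$$

If $v$ is a length vector, not necessarily normalized, in the level-$k$ cylinder of $\lambda$, then $u_{v,k}$ maps the floors of $T_\lambda$ affinely onto those of $T_v$. So it conjugates $T_\lambda$ to $T_v$ outside the top floors:
$$u_{v,k}(Tx)=u_{v,k}(x)+(\Omega v)_\alpha\qquad(x\in I_\alpha\text{ not in a top floor}). \tag{5}$$
By linearity, (5) holds for all $v\in\mathbb R^d$.

For $v\in V^s$, (2) and (4) show that $u_{v,k}$ converges uniformly to a continuous function $u_v$. Put
$$W(\lambda)=\Big\{v\in V^s:\sum_\alpha v_\alpha=0\Big\},\qquad\text{so that}\qquad V^s=\mathbb R\lambda\oplus W(\lambda).$$

**Definition.** The parameter $\lambda$ is *obstructed* for $f$ if $\int u_v\,df\ne0$ for some $v\in W(\lambda)$.

This is a measurable condition. Part (a) of the next lemma is essentially Zorich's deviation bound [Z2]. Part (b) is a version of the correction estimates of [MMY, CF, FU].

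**Lemma 3.** There are $\theta\in(0,1)$ and $C$, depending only on $\pi$, such that for a.e. $\omega$ and every mean-zero $f$ of bounded variation:

* **(a)** $\sup|S_nf|=O(n^\theta)$.
* **(b)** If $\lambda$ is unobstructed, the sum of $f$ over any level-$k$ passage is at most $CK(\sigma^k\omega)^2\operatorname{Var}f$ in absolute value, and $\sup|S_nf|\le n^{o(1)}$.

*Proof.* Write $K_k=K(\sigma^k\omega)$. By (2) and (4),
$$\|u_{v,k}-u_v\|_\infty\le CK_k|v^k|\quad(v\in V^s),\qquad\|u_{v,k}\|_\infty\le CK_k|v^k|\quad(v\in V^u).$$
In the second bound, the term $\|u_{v,0}\|_\infty\le|v|$ is covered by $l=-1$ in (2). For $v\in\ker\Omega$, (5) shows that $u_{v,k}$ is constant along passages. Its supremum is then its supremum on $I^k$, which is at most $|v^k|$. Hence, for any $v$ with stable component $v_s$,
$$\|u_{v,k}-u_{v_s}\|_\infty\le CK_k^2|v^k| .$$

Let $f^k_\alpha$ be the average of $S_{q^k_\alpha}f$ over $I^k_\alpha$. Since the floors are disjoint intervals, the sum of $f$ over any passage of that level and type is within $\operatorname{Var}f$ of $f^k_\alpha$. Put $D(u)=f(1^-)u(1)-\int u\,df$. Integration by parts gives $\langle v^k,f^k\rangle=\int f\,u_{v,k}'\,dx=D(u_{v,k})$. Consequently
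$$|\langle v^k,f^k\rangle-D(u_{v_s})|\le CK_k^2|v^k|\operatorname{Var}f. \tag{6}$$

Now $D(u_\lambda)=\int f=0$. If $\lambda$ is unobstructed, then $D(u_{v_s})=0$ for all $v$. As $v^k$ is arbitrary, (6) gives the first assertion of (b).

In general, write $v_s=c\lambda+v_*$, with $v_*$ in the sum of the other stable Oseledets spaces. Their exponents are at least $-\theta'$ for some $0\le\theta'<\theta_1$. Thus $|v_*|\le e^{\theta'k+o(k)}|v^k|$ uniformly in $v$. By (6), passage sums of level $k$ are at most $e^{\theta'k+o(k)}$. In the unobstructed case they are at most $e^{o(k)}$.

Decompose an orbit segment of length $n$ into maximal passages. At most $2\|Z_k\|$ of them have level $k$. By (3), only levels $k\le(\theta_1^{-1}+o(1))\log n$ occur. This proves the rest of (b), and proves (a) for any $\theta\in(\theta'/\theta_1,1)$. ∎

From now on, $\varepsilon_0$ is the constant of Lemma 2 for this $\theta$.

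### 3.3 Good scales

**Lemma 4.** Given $f$ and $\eta\in(0,1)$, there is $L\ge1$ with the following property. For a.e. $\lambda$, all $m$ outside a set of upper density at most $\eta$ satisfy, with $N=2^m$:

* **(a)** For all $x\in I$, all intervals $J\subset I$ and all $n\in[N,2N]$,
$$\big|S_n\chi_J(x)-n|J|\big|\le\eta n|J|+L .$$
* **(b)** If $\lambda$ is unobstructed, then for every $y\in I$ there are $n\le LN$ and at least $N/L$ integers $i\in(0,n)$ with $|S_nf(T^{-i}y)|\le L$.

*Proof.* Define $k=k(m)$ by $|I^{k+1}|<1/N\le|I^k|$. The function $r(\omega)=-\log_2|I^1|$ is positive and integrable. A given $k$ comes from at most $1+r(\sigma^k\omega)$ values of $m$, and $m/k(m)\to\int r\,d\mu$. By the ergodic theorem, for any finite measurable function $P$ on $X$, the set $\{m:P(\sigma^{k(m)}\omega)>L\}$ has upper density at most
$$\int_{\{P>L\}}(1+r)\,d\mu\Big/\int r\,d\mu .$$
This tends to $0$ as $L\to\infty$.

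Call a quantity *controlled* if it is bounded by a finite measurable function of $\sigma^k\omega$. It suffices to prove (a) and (b) with controlled constants. We may also assume that $k$ exceeds any given controlled quantity.

(a) Let $\zeta=\eta/5$. A fixed positive block occurs infinitely often in the past of $\sigma^k\omega$, and it contracts Hilbert's projective metric. So we can choose $0\le l<l'<k$, with $k-l$ controlled, such that all entries of $B_{l',k}$ are at least $1/\zeta$, and $B=B_{l,l'}$ is positive with
$$B(\beta,\alpha)B(\beta',\alpha')\le(1+\zeta)B(\beta,\alpha')B(\beta',\alpha)\qquad\text{for all indices}.$$
Multiply this inequality, and the one with $\alpha,\alpha'$ exchanged, by $q^l_{\beta'}\lambda^{l'}_{\alpha'}$, and sum over $\alpha',\beta'$. This gives
$$(1+\zeta)^{-1}\le\frac{B(\beta,\alpha)}{\lambda^l_\beta\,q^{l'}_\alpha}\le1+\zeta .$$
Here $B(\beta,\alpha)$ is the number of visits of a level-$l'$ passage of type $\alpha$ to any one level-$l$ floor of type $\beta$. Moreover, $\max q^{l'}\le\zeta\min q^k\le\zeta/|I^k|\le\zeta n$.

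Approximate the orbit segment from inside and outside by level-$l'$ passages, and $J$ by level-$l$ floors. We obtain
$$(1-\zeta)(1-2\zeta)\,n\,(|J|-2|I^l|)\le S_n\chi_J(x)\le(1+\zeta)(1+2\zeta)\,n\,(|J|+2|I^l|).$$
Since $n|I^l|\le2|I^l|/|I^{k+1}|$ is controlled, (a) follows.

(b) We have $\min q^k\ge\max q^{l'}\ge1/|I^{l'}|$, so $N/\min q^k$ is controlled. Choose $k'>k$ with $k'-k$ controlled and $B_{k,k'}$ positive, and put $R=2\max q^{k'}$. Then $R/N\le2|I^k|/\min\lambda^{k'}$ is controlled.

Every orbit segment of length $R$ contains a level-$k'$ passage, and hence a level-$k$ passage of type $1$. Put $q=q^k_1$. There are therefore $a\in[q,R]$ and $b\in[1,R]$ with $T^{-a}y,T^by\in I^k_1$. Let $n=a+b$.

The sum $S_nf(T^{-a}y)$ runs over at most $2R/\min q^k$ level-$k$ passages, so it is controlled by Lemma 3(b). For $0\le j<q$,
$$|S_nf(T^{j-a}y)-S_nf(T^{-a}y)|=|S_jf(T^by)-S_jf(T^{-a}y)|\le\operatorname{Var}f .$$
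The $q$ integers $i=a-j$ have the required property. ∎

We call the integers $m$ satisfying (a) and (b) *good*.

**Lemma 5.** Fix $\eta$, $L$, a typical $\lambda$, and $\phi\in C[0,1]$. Let $m\to\infty$ along good integers, with $N=2^m$. For each $m$ take $n\in[N,2N]$, an orbit segment $x_j=T^jx$, and points $x_j'\in I$ with
$$x_j'=x_j+\frac{\phi(x_j)+o(1)}N\qquad\text{uniformly in }0\le j<n .$$
Then for every $\psi$ of bounded variation,
$$\limsup\Big|\sum_{j<n}\big(\psi(x_j')-\psi(x_j)\big)-\frac nN\int\phi\,d\psi\Big|\le(2\eta\|\phi\|_\infty+L)\operatorname{Var}\psi. \tag{7}$$
If $\psi$ is absolutely continuous, the left side is $0$.

*Proof.* The sum equals $\int c\,d\psi$, where
$$c(y)=\#\{j:x_j<y\le x_j'\}-\#\{j:x_j'<y\le x_j\}.$$
Only points $x_j$ within $O(1/N)$ of $y$ contribute, so $c$ is uniformly bounded by Lemma 4(a). These points are displaced by $(\phi(y)+o(1))/N$. Thus $c(y)$ lies between the signed numbers of visits to two intervals with endpoint $y$ and signed lengths $(\phi(y)\pm o(1))/N$. For each $y\in(0,1)$, Lemma 4(a) gives
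$$\limsup\big|c(y)-\tfrac nN\phi(y)\big|\le2\eta\|\phi\|_\infty+L .$$
Fatou's lemma yields (7).

By Lemma 3(a) and approximation, Birkhoff averages of continuous functions converge uniformly. Together with the mean value theorem, this makes the left side of (7) vanish for $\psi\in C^1[0,1]$. An absolutely continuous $\psi$ can be approximated in variation by $C^1$ functions, and (7) bounds the error. ∎

## 4. Obstructions produce essential values

**Proposition 6.** Fix $f$. For almost every obstructed $\lambda$ we have $E(\lambda)\ne\{0\}$. If $f$ is absolutely continuous, then $E(\lambda)=\mathbb R$ for almost every obstructed $\lambda$.

*Proof.* Suppose not. Proper closed subgroups of $\mathbb R$ are discrete, so there is a positive measure set $A\subset\Lambda_0$ of obstructed parameters on which one of the following holds:

* **(I)** $E(\lambda)=\{0\}$;
* **(II)** $f$ is absolutely continuous, and $E(\lambda)\cap(0,3t]=\emptyset$ for a fixed $t>0$.

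**Step 1: uniform constants.** Choose $v(\lambda)\in W(\lambda)$ measurably with $\int u_{v(\lambda)}\,df=1$. Choose $\gamma>0$ so that all negative exponents are less than $-2\gamma$. By the theorems of Lusin and Egorov, we may shrink $A$ to a compact set of positive measure on which $v$ is continuous, (3) holds uniformly, and
$$|v(\lambda)^j|\le Ce^{-2\gamma j}\quad(j\ge0),\qquad\|u_{v(\lambda)}\|_\infty\le U$$
for some constants $C,U$.

Choose $0<\eta<\min(1,\varepsilon_0/2)$ with $8\eta U\operatorname{Var}f\le1$, and take $L$ from Lemma 4. In case (I), set $t=4L\operatorname{Var}f$. In both cases, $Q=[t/3,3t]$ misses $E(\lambda)$ for all $\lambda\in A$. Apply Lemma 1 to normalized Lebesgue measure on $A$. We get a compact $\mathcal K\subset A\times I$ with $|\mathcal K|>(1-\varepsilon_0/2)|A|$.

**Step 2: the perturbation.** For large $m$, put
$$N=2^m,\qquad k=\left\lceil\frac{\log N}{\theta_1-\gamma}\right\rceil .$$
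In each level-$k$ cylinder $\mathcal C$ meeting $A$, pick a point $\lambda_{\mathcal C}\in A\cap\mathcal C$. For $\lambda\in A\cap\mathcal C$, define
$$w=v(\lambda_{\mathcal C}),\qquad\lambda'=\lambda+\frac tNw,\qquad h(x)=x+\frac tNu_{w,k}(x),\qquad\Psi_m(\lambda,x)=(\lambda',h(x)).$$
Here $w^j$ and $u_{w,j}$ are computed with the matrices and towers of $\lambda$.

The first $k$ matrices of $\lambda$ and $\lambda_{\mathcal C}$ coincide. Hence $|w^j|\le Ce^{-2\gamma j}$ for $j\le k$, and $|w^{k+1}|\le e^{-2\gamma k+o(k)}$. By (3), uniformly on $A$,
$$\frac{t\,|w^j|}{N\min_\alpha\lambda^j_\alpha}\le e^{-\gamma k+o(k)}\quad(j=k,k+1),\qquad N|I^k|\le e^{-\gamma k+o(k)}. \tag{8}$$
By (3) and (4), again uniformly on $A$,
$$\|u_{w,k}-u_{w,l}\|_\infty\le C'e^{-\gamma l}\qquad(0\le l\le k). \tag{9}$$

Since $\sum w_\alpha=0$, the first estimate in (8) shows that $\lambda'\in\Lambda\cap\mathcal C$. It also shows that $h=u_{\lambda',k}$ is a piecewise affine homeomorphism of $I$ with slopes $1+o(1)$. By (5), $hT_\lambda=T_{\lambda'}h$ outside the top floors of level $k$.

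On $A\cap\mathcal C$, the map $\lambda\mapsto\lambda'$ is a translation with image in $\mathcal C$. So $\Psi_m$ is injective, and by Fubini's theorem it changes the measure of any set by a factor $1+o(1)$. By (9) with $l=0$, it moves points by $O(1/N)$. Compactness of $\mathcal K$ now gives $|\Psi_m(\mathcal K)\setminus\mathcal K|\to0$, and hence
$$|\mathcal K\setminus\Psi_m^{-1}\mathcal K|\to0. \tag{10}$$

**Step 3: simultaneous returns.** Let
$$Y_m'(\lambda)=\{x:(\lambda,x)\in\mathcal K,\ \Psi_m(\lambda,x)\in\mathcal K\},$$
with $Y'_m=\emptyset$ for the finitely many small $m$. By (10),
$$\lim_{m\to\infty}\int_A|I\setminus Y_m'(\lambda)|\,d\lambda=|A|-|\mathcal K|<\frac{\varepsilon_0}2|A| .$$
By Fatou's lemma, a positive measure set of $\lambda\in A$ satisfies
$$\liminf_{M\to\infty}\frac1M\sum_{m<M}|I\setminus Y_m'(\lambda)|<\frac{\varepsilon_0}2 .$$
Fix one such $\lambda$ for which the almost sure statements of Section 3 hold.

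If $m$ is not good, put $Y_m=\emptyset$. Otherwise, let $Y_m$ be $Y_m'(\lambda)$ with the top $2N$ floors of each level-$k$ tower removed. The removed set has measure at most $2N|I^k|$, which tends to $0$ by (8).

Lemma 2 now applies. For infinitely many good $m$, it gives $x$ and $n\in[N,2N)$ with $x,T^nx\in Y_m$ and $|S_nf(\lambda,x)|\le1$. Put $z=(\lambda,x)$ and $z'=\Psi_m(z)$. Since $x$ is not in the top $2N$ floors,
$$\mathcal T^jz'=\Psi_m(\mathcal T^jz)\qquad(0\le j\le n).$$
So conditions 1–3 of Lemma 1 hold along this sequence.

**Step 4: the drift.** The cylinders shrink to $\lambda$ and $v$ is continuous on $A$, so $w\to v(\lambda)$. Hence $u_{w,l}\to u_{v(\lambda),l}$ for each fixed $l$. By (9), $u_{w,k}\to u_{v(\lambda)}$ uniformly.

Apply Lemma 5 with $x_j'=h(T^jx)$ and $\phi=t\,u_{v(\lambda)}$ to
$$\Delta=S_nf(z')-S_nf(z)=\sum_{j<n}\big(f(h(T^jx))-f(T^jx)\big).$$
In case (I),
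$$\limsup|\Delta-tn/N|\le(2\eta tU+L)\operatorname{Var}f\le t/2 .$$
In case (II), this limit superior is $0$. Since $1\le n/N<2$, in both cases $\Delta\in Q$ for large $m$. This is condition 4, and we have contradicted Lemma 1. ∎

## 5. Isolating a discontinuity

Fix $p\in(0,1)$ and let $J=(p-\delta/N,\,p+\delta/N)$. Say that $p$ is *$(N,\delta,\eta)$-isolated* if:

* $J\subset I$, and for $|j|\le N$ the maps $T^j|_J$ are translations with pairwise disjoint images;
* $|df|\big(\bigcup_{|j|\le N}T^jJ\setminus\{p\}\big)\le\eta$.

**Lemma 7.** Fix $f$, $p$ and $\eta>0$. For a.e. $\lambda$ there is $\delta>0$ such that $p$ is $(2^m,\delta,\eta)$-isolated for a set of $m$ of upper density greater than $1/2$.

*Proof.* We view lines in $\Lambda$ as horocycles, as in [MW]. We use Masur's theorem [Ma]: a compact translation surface has $O(R^2)$ saddle connections of length at most $R$. Finitely many marked points may be counted as singularities, as one sees by passing to a branched cover.

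Put $\tau_\alpha=\pi(\alpha)-\alpha$, so $\sum\tau_\alpha=0$. Form two broken lines from $(0,0)$ to $(1,0)$ with the vectors $(\lambda_\alpha,\tau_\alpha)$, one in the natural order and one in the order given by $\pi$. By irreducibility, the first lies above the horizontal axis and the second below it. Gluing corresponding sides gives the standard suspension $M_\lambda$.

The vertical flow on $M_\lambda$ has first return map $T_\lambda$ on $I\times\{0\}$. The return times are at most a constant $H$ depending only on $\pi$. The surface $M_{\lambda+t\tau}$ is the image of $M_\lambda$ under the shear $(a,b)\mapsto(a+tb,b)$, which fixes $I\times\{0\}$ pointwise.

Fix $y\in(0,1)\setminus\{p\}$, and mark $p$, $y$ and all vertices. Every saddle connection then has an integer vertical component. Let $\mathcal B_y(N,\delta)$ be the set of $\lambda$ for which some saddle connection has holonomy $(a,b)$ with $|a|\le2\delta/N$ and $|b|\le3HN$. We claim that
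$$\lim_{\delta\to0}\limsup_{N\to\infty}|\mathcal B_y(N,\delta)|=0. \tag{11}$$

Consider a compact segment of a line $\lambda+t\tau$ in $\Lambda$. Horizontal saddle connections have lengths independent of $t$ and bounded below, so they do not contribute for large $N$. A saddle connection of $M_\lambda$ with $b\ne0$ satisfies $|a+tb|\le2\delta/N$ on a set of $t$ of length at most $4\delta/(N|b|)$. That set meets our segment only if $|a|=O(|b|)$.

By Masur's bound and a dyadic decomposition, the sum of $1/|b|$ over such saddle connections with $|b|\le3HN$ is $O(N)$. So the bad part of the segment has length $O(\delta)$ for large $N$. Exhausting by compact segments proves the analogue of (11) on each line. Fubini's theorem, Fatou's lemma and bounded convergence then give (11).

If $\lambda\notin\mathcal B_y(N,\delta)$, the rectangle $|a|<2\delta/N$, $|b|<3HN$ immerses isometrically around $p$, and only its centre maps to a marked point. Put $J'=(p-2\delta/N,p+2\delta/N)$. Then $J'\subset I$, and for $|j|\le2N$ the map $T^j|_{J'}$ is a translation whose image avoids $y$. For $j\ne0$ the image also avoids $p$, so $T^jJ\cap J=\emptyset$. Thus the first condition of isolation holds, and $y\notin\bigcup_{|j|\le N}T^jJ$.

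For the second condition, write
$$\int_\Lambda|df|\Big(\bigcup_{|j|\le N}T^jJ\setminus\{p\}\Big)d\lambda=\int_{y\ne p}\Big|\Big\{\lambda:y\in\bigcup_{|j|\le N}T^jJ\Big\}\Big|\;|df|(y).$$
By (11), Fatou's lemma and bounded convergence, the limit superior in $N$ of the right side tends to $0$ with $\delta$. Markov's inequality now gives
$$\beta(\delta):=\limsup_{N\to\infty}\big|\{\lambda:p\text{ is not }(N,\delta,\eta)\text{-isolated}\}\big|\longrightarrow0\qquad(\delta\to0).$$
By Fatou's lemma, the lower density of the set of $m$ for which isolation fails has mean at most $\beta(\delta)$. It is therefore less than $1/2$ outside a set of $\lambda$ of measure at most $2\beta(\delta)$. Let $\delta\to0$. ∎

## 6. Proofs of the main results

### Theorem B(a)

We follow two nearby orbits that are split by the discontinuity, a Ratner-type argument also used in [CR].

Fix a typical $\lambda$ satisfying Proposition 6, Lemma 4 with $\eta=1/4$, and Lemma 7 for each of the countably many jump points and every rational $\eta>0$. There are a power of two $L$ and a set of $m$ of lower density at least $3/4$ for which, with $N=2^m$:

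$(*)$ For every $y\in I$ there are $n\le LN$ and a set $P$ of at least $N/L$ integers $i\in(0,n)$ with $\operatorname{dist}(S_nf(T^{-i}y),E(\lambda))\le L$.

Indeed, if $\lambda$ is unobstructed, this follows from Lemma 4(b). If $\lambda$ is obstructed, then $E(\lambda)\ne\{0\}$, so all real numbers are within a bounded distance of $E(\lambda)$. We then take $n=2N$ and $P=\{1,\dots,N\}$.

Suppose a jump $s=df(\{p\})$ is not in $E(\lambda)$. Choose a rational $\eta>0$ such that $Q=[s-\eta,s+\eta]$ misses $E(\lambda)$, and take $\delta$ from Lemma 7. Comparing densities, we find infinitely many $N=2^m$ for which $(*)$ holds and $p$ is $(LN,\delta,\eta)$-isolated. Apply Lemma 1 to the Dirac mass at $\lambda$. We regard the resulting set $\mathcal K$ as a subset of $I$, and require $|I\setminus\mathcal K|<\delta/(4L^2)$.

For each such $N$, take $n$ and $P$ from $(*)$ at the point $p$. Put $\xi=\delta/(LN)$. For $(i,y)\in P\times(p-\xi,p)$, define
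$$x=T^{-i}y,\qquad x'=T^{-i}(y+\xi).$$
The domain of $(i,y)$ has measure at least $\delta/L^2$. By isolation, the four maps sending $(i,y)$ to $x$, $x'$, $T^nx$ and $T^nx'$ are injective and preserve measure. So for some $(i,y)$ all four points lie in $\mathcal K$.

We have $|x-x'|=|T^nx-T^nx'|=\xi\to0$. By disjointness of the iterates of $(p-\xi,p+\xi)$,
$$|S_nf(x)-S_nf(T^{-i}p)|\le\operatorname{Var}f ,$$
so $S_nf(x)$ stays at bounded distance from $E(\lambda)$. Finally,
$$S_nf(x')-S_nf(x)=\sum_{j=-i}^{n-i-1}df\big((T^jy,\,T^jy+\xi]\big)\in Q,$$
because the interval with $j=0$ contains $p$, and the remaining mass is at most $\eta$. This contradicts Lemma 1. ∎

### Theorem A

We may assume $f\ne0$. Let $H\subset G$ be the nonzero closed group generated by the jumps of $f$. By Theorem B(a), $H\subset E(\lambda)$ for a.e. $\lambda$.

Every bounded invariant function $F$ on $I\times G$ is then $H$-periodic. For $G=\mathbb R$ this is the definition of $E(\lambda)$. For $G=b\mathbb Z$, apply the definition to the invariant function $F(x,b\lfloor r/b\rfloor)$ on $I\times\mathbb R$.

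If $H=\mathbb R$, ergodicity of $T$ finishes the proof. Otherwise $H=a\mathbb Z$, and $f\equiv c\pmod H$ with $c=f(0)$. So $F$ descends to a function on $I\times G/H$ that is invariant under the product of $T$ and the rotation by $c$.

That rotation is ergodic, since $c$ topologically generates the compact group $G/H$. Its eigenvalues form a countable set independent of $\lambda$. A product of two ergodic probability-preserving maps is ergodic if their only common eigenvalue is $1$. It therefore suffices to show that a fixed $\zeta\ne1$ is an eigenvalue of $T_\lambda$ only for a null set of $\lambda$.

If $\pi$ is not a cyclic shift, a.e. $T_\lambda$ is weakly mixing by Avila and Forni [AF]. If $\pi$ is a cyclic shift, $T_\lambda$ is the rotation by the sum of some, but not all, of the $\lambda_\alpha$. Then $\zeta$ is an eigenvalue for only countably many values of that sum. ∎

### Theorem B(b)

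Replacing $f$ by $-f$ if necessary, assume $c=\int f'\,dx>0$. Fix a typical $\lambda$ and suppose $E(\lambda)$ is discrete. Let $\Sigma$ be the finite set consisting of the jump points of $f$ and the right endpoints of the $I_\alpha$. Choose $t>0$ so small that $Q=[ct/2,3ct]$ misses $E(\lambda)$ and $2t\,\#\Sigma<\varepsilon_0/4$.

Take $\mathcal K\subset I$ from Lemma 1 for the Dirac mass at $\lambda$, with $|I\setminus\mathcal K|<\varepsilon_0/8$. Use Lemma 4 with $\eta\le\varepsilon_0/4$. For good $m$ and $N=2^m$, let $Y_m$ be the set of $x$ such that $x,x+t/N\in\mathcal K$ and
$$(T^jx,\,T^jx+t/N]\cap\Sigma=\emptyset\qquad(0\le j<2N).$$
Then $|I\setminus Y_m|\le\varepsilon_0/2+t/N$. For the other $m$, put $Y_m=\emptyset$.

For infinitely many good $m$, Lemma 2 gives $x$ and $n\in[N,2N)$ with $x,T^nx\in Y_m$ and $|S_nf(x)|\le1$. Put $x'=x+t/N$. Then $T^jx'=T^jx+t/N$ for $j\le n$, and the jumps of $f$ do not contribute to $S_nf(x')-S_nf(x)$. Apply Lemma 5 with $\phi\equiv t$ to the absolutely continuous part of $f$:
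$$S_nf(x')-S_nf(x)=ctn/N+o(1).$$
This lies in $Q$ for large $m$, contradicting Lemma 1. ∎

### Theorem B(c)

Apply Proposition 6 to the obstructed parameters and Lemma 3(b) to the others. ∎

### Corollary C

For a.e. $\lambda$, $\dim W(\lambda)=g-1\ge1$. Choose $0\ne v\in W(\lambda)$ measurably. The continuous function $u_v$ has increment $v_\alpha$ over $I_\alpha$, so it is not constant. It therefore has a nonzero Fourier coefficient at some nonzero frequency.

Thus $\int u_v\,df$ is a nontrivial, absolutely convergent linear form in the independent atomless variables $a_j,b_j$, and is almost surely nonzero. By Fubini's theorem, for almost every $f$, almost every $\lambda$ is obstructed. Proposition 6 applies. ∎
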